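\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sP}{\mathsf{P}}

\begin{document}

\title[Unbounded Sobolev norms on periodic quantum graphs]
{Unbounded Sobolev norms for the cubic NLS equation on periodic quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cubic nonlinear Schr\"odinger equation on the line is integrable, and the
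Sobolev norms of its solutions stay bounded. We show that this fails as soon as
the line is allowed to branch periodically. For every periodic graph other than
the line, with Baire generic edge lengths, a generic initial condition in $H^s$,
$1<s\le 2$, gives a solution which is unbounded in $H^s$. The same holds under an
explicit spectral condition, which is satisfied by the necklace graph with links
of any length and by the equilateral ladder. Both signs of the nonlinearity are
covered. In particular, no standing wave on these graphs is stable in the norm
of strong solutions. The proof rests on an exact solution of the amplitude
equations for Bloch waves, in which a slow front lifts edge-localized modes to
high frequencies.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the cubic NLS (nonlinear
Schr\"odinger) equation
\begin{equation}\label{nls}
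i\Psi_t+\Delta\Psi+2\sigma|\Psi|^2\Psi=0
\end{equation}
on a quantum graph $\Gamma$, in the focusing case $\sigma=1$ and in the
defocusing case $\sigma=-1$. The graph is connected and {\em periodic}. This
means that a length-preserving automorphism $\T$ generates a free action of $\Z$,
and that the quotient $\Gamma_0=\Gamma/\Z$ has a finite set $\E$ of edges, with
lengths $\ell=(\ell_e)\in(0,\infty)^{\E}$. A vertex of degree one is called
{\em terminal} and its edge is called {\em pendant}. At each vertex we impose the
Neumann--Kirchhoff (NK) conditions: the function is continuous and its outward
derivatives add up to zero (see \cite{BK} for the linear theory).

For $0\le s\le2$, let $H^s_{\rm NK}(\Gamma)$ be the domain of $(1-\Delta)^{s/2}$,
with the norm
\[
\|\Psi\|_s:=\|(1-\Delta)^{s/2}\Psi\|_{L^2(\Gamma)}.
\]
Weak solutions correspond to $s=1$ and strong solutions to $s=2$. Equation
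\eqref{nls} is globally well-posed for $1\le s\le2$, and conservation of the
energy and the mass,
\begin{equation}\label{conserved}
E(\Psi)=\|\Psi'\|^2_{L^2(\Gamma)}-\sigma\|\Psi\|^4_{L^4(\Gamma)},\qquad
Q(\Psi)=\|\Psi\|^2_{L^2(\Gamma)},
\end{equation}
keeps $\|\Psi(t)\|_1$ bounded for all times.

Most of what is known about the NLS flow on graphs concerns standing waves
$\Phi(x)e^{-i\omega t}$ (see the survey \cite{KNP}). On graphs with finitely many
edges, states of large mass localized on one edge were constructed in
\cite{AST,BMP}. Kairzhan and Pelinovsky \cite{KP} constructed positive states
localized on several edges. For pulses on pendant and looping edges they computed
the Morse index and concluded that only the single-pulse states are orbitally
stable. On periodic graphs, small standing waves of the necklace graph were found
in \cite{PS}, and its small wave packets were shown in \cite{GPS} to follow the
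integrable NLS equation on the line for long finite times. Dovetta \cite{D} proved
that ground states of every mass exist on every periodic graph when $\sigma=1$.
His compactness result and the argument of \cite{CL} make the set of ground states
stable in $H^1_{\rm NK}(\Gamma)$.

These stability results come from \eqref{conserved}, and they give no control of
stronger norms. On the line such control is provided by integrability, which
keeps every $H^s$ norm with $s\ge 0$ bounded \cite{KT}. On a graph the equation is
still integrable inside each edge. The question is therefore whether the vertices
alone can drive a solution to arbitrarily high frequencies.

This is the analogue for graphs of Bourgain's problem on unbounded Sobolev norms
\cite{B}. On the two-dimensional torus, arbitrarily large finite growth was
obtained by Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}. Unbounded
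solutions were constructed on $\R\times\mathbb{T}^d$, $2\le d\le4$, by Hani,
Pausader, Tzvetkov, and Visciglia \cite{HPTV}, and on $\mathbb{T}^2$ in a recent
preprint of Chen \cite{Chen}. These works need at least two space dimensions. In
one dimension, growth is known for other models, such as the cubic Szeg\H{o}
equation \cite{GG} and a fractional quasilinear equation \cite{MM}. We know of no
earlier example of an unbounded solution of \eqref{nls} on a quantum graph.

{\em We prove that on periodic graphs unbounded solutions exist and are generic.}
The construction starts from one linear mode localized on finitely many edges.
Recall that a {\em Bloch function} with quasi-momentum $\theta$ and eigenvalue
$\lambda$ is a solution of $-\Delta\Phi=\lambda\Phi$ which satisfies the NK
conditions and $\Phi\circ\T=e^{i\theta}\Phi$.

\begin{assumption}\label{ass}
There is $k_0>0$ with the following properties.
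\begin{enumerate}
\item[(a)] The operator $-\Delta$ has a compactly supported eigenfunction $f$ with
eigenvalue $k_0^2$ which vanishes at all non-terminal vertices.
\item[(b)] For some $\theta_0\in\R$, the Bloch functions with quasi-momentum
$\theta_0$ and eigenvalue $k_0^2$ form a one-dimensional space.
\end{enumerate}
\end{assumption}

Our first theorem gives arbitrarily large growth from arbitrarily small data.

\begin{theorem}\label{th-growth}
Let $\Gamma$ satisfy Assumption \ref{ass}, let $\sigma=\pm1$, and let $1<s\le2$.
For all $\delta,R>0$ there are a strong solution $\Psi$ of \eqref{nls} and a time
$t_0>0$ such that
\begin{equation}\label{growth}
\|\Psi(0)\|_s<\delta,\qquad \|\Psi(t_0)\|_s>R.
\end{equation}
\end{theorem}

The second theorem turns finite growth into infinite growth.

\begin{theorem}\label{th-unbounded}
Let $\Gamma$ satisfy Assumption \ref{ass}, let $\sigma=\pm1$, and let $1<s\le2$.
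The initial data for which
\begin{equation}\label{unbounded}
\limsup_{t\to+\infty}\|\Psi(t)\|_s=\limsup_{t\to-\infty}\|\Psi(t)\|_s=\infty
\end{equation}
form a dense $G_\delta$ subset of $H^s_{\rm NK}(\Gamma)$.
\end{theorem}

The third theorem shows that no particular topology is needed.

\begin{theorem}\label{th-generic}
Fix any periodic graph with a vertex of degree at least three. There is a dense
$G_\delta$ set of length vectors $\ell\in(0,\infty)^{\E}$ for which the
conclusions of Theorems \ref{th-growth} and \ref{th-unbounded} hold for both
values of $\sigma$ and all $s\in(1,2]$.
\end{theorem}

\begin{remark}
A periodic graph with no vertex of degree at least three is the line, where all
solutions are bounded \cite{KT}. Thus the topological condition in Theorem
\ref{th-generic} is necessary and sufficient. On the graphs of Theorems
\ref{th-unbounded} and \ref{th-generic}, no conserved functional on
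$H^s_{\rm NK}(\Gamma)$, $1<s\le2$, can have bounded sublevel sets. In this sense
the higher conservation laws of the line have no counterpart there.
\end{remark}

\begin{remark}
On these graphs, every $H^2$ neighborhood of every standing wave contains data
satisfying \eqref{unbounded} with $s=2$. This holds whatever the Morse index is,
and it includes the ground states and the zero solution. Stability in the energy
space therefore does not extend to the norm of strong solutions.
\end{remark}

\begin{remark}
Several ingredients have known precedents. Transfer of mass along a chain of
resonant quartets is the scheme of \cite{CKSTT}. The use of Baire's theorem follows
\cite{H,GG}. Amplitude equations for interacting Bloch waves were justified for
periodic potentials in \cite{GMS,DH}, and Section \ref{sec-claim2} adapts this
method. The description of high frequencies by a linear flow on a torus goes back
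to \cite{BG}. The main new step is the controlled front of Section
\ref{sec-claim1}, which is in the spirit of the slow pulses of self-induced
transparency \cite{MH}. It needs the coupling coefficients to be nonzero, but it
needs no lower bound on them.
\end{remark}

Section \ref{sec-prelim} collects facts about the flow and the Bloch functions.
Section \ref{sec-waves} selects a closed family of resonant waves. Theorem
\ref{th-growth} is proved in Section \ref{sec-growth}, and Theorems
\ref{th-unbounded} and \ref{th-generic} in Section \ref{sec-unbounded}. Section
\ref{sec-examples} treats the necklace, ladder, and comb graphs and lists what
remains open.

\section{Preliminary results}\label{sec-prelim}

The letter $M$ denotes constants which may change from line to line.

\begin{lemma}\label{lem-flow}
Let $1\le s\le2$. Each $\Psi_0\in H^s_{\rm NK}(\Gamma)$ generates a unique solution
$\Psi\in C(\R;H^s_{\rm NK}(\Gamma))$. Its $H^1$ and $L^\infty$ norms are bounded in
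terms of $\|\Psi_0\|_1$, uniformly in $t$ and $\ell$. If
$\tilde\Psi\in C([0,t_0];H^1_{\rm NK}(\Gamma))$ solves \eqref{nls} with a
right-hand side $r$ and $|\Psi|,|\tilde\Psi|\le M$, then
\begin{equation}\label{stability}
\|\Psi(t_0)-\tilde\Psi(t_0)\|_0\le e^{6M^2t_0}
\Big(\|\Psi(0)-\tilde\Psi(0)\|_0+\int_0^{t_0}\|r(t)\|_0\,dt\Big).
\end{equation}
\end{lemma}

\begin{proof}
Integration along an infinite path gives
$\|u\|^2_{L^\infty}\le2\|u\|_0\|u'\|_0$, so that $E$ and $Q$ control the $H^1$ and
$L^\infty$ norms. Next,
\begin{equation}\label{tame}
\|uw\|_s\le M(\|u\|_s\|w\|_1+\|u\|_1\|w\|_s).
\end{equation}
For $s=1,2$ this follows edge by edge from the Gagliardo--Nirenberg inequality,
since products preserve the NK conditions. For $1<s<2$, let $u_i$ be the spectral
projection of $u$ to $2^i\le(1-\Delta)^{1/2}<2^{i+1}$ and write
$uw=\sum u_iw_{\le i}+\sum w_iu_{<i}$. The case $s=2$ gives
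\[
\|u_iw_{\le i}\|_0+4^{-i}\|u_iw_{\le i}\|_2\le M\|u_i\|_0\|w\|_1,
\]
and dyadic summation yields \eqref{tame}. Global existence now follows from the
contraction principle, conservation of \eqref{conserved}, and Gronwall's
inequality. The bound \eqref{stability} follows from Duhamel's formula and
Gronwall's inequality in $L^2$.
\end{proof}

Fix a function $y:\Gamma\to\R$ which is smooth on the edges, constant near each
vertex, and satisfies $y\circ\T=y+1$. Bloch functions have the form
$\Phi=e^{i\theta y}\phi$, where $\phi$ is an eigenfunction of
\[
H(\theta):=-(\partial_x+i\theta y')^2,\qquad
{\rm Dom}\,H(\theta)=H^2_{\rm NK}(\Gamma_0).
\]
This is a self-adjoint analytic family of type (A) with compact resolvent. Hence
its eigenvalues, with multiplicity, are given by countably many real-analytic
{\em branches} $\Lambda_i:\R\to[0,\infty)$ \cite[Theorem VII.3.9]{Kato}. The value
of a constant branch is called a {\em flat band}.

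For small $\theta$ the lowest eigenvalue $\lambda_*(\theta)$ is simple and even in
$\theta$, and its eigenfunction is uniformly close to a nonzero constant.
Integration from $x$ to $\T x$ gives
$|e^{i\theta}-1|\,|\Phi(x)|\le M\|\Phi'\|_{L^2(\Gamma_0)}$. Therefore
\begin{equation}\label{bottom}
\lambda_*(\theta)=D\theta^2+\mathcal O(\theta^4),\qquad D>0.
\end{equation}

We parametrize the edges by $[0,\ell_e]$ in a periodic way, so that $x=0$ is never
terminal. For $\lambda=k^2$ with $k>0$, write
$\Phi=\alpha_e\cos kx+\beta_e\sin kx$ on one representative of each $e\in\E$. After
the derivative conditions are divided by $k$, the NK conditions become a square
system
\[
S(k\ell,\theta)(\alpha,\beta)=0.
\]
The entries of $S(z,\theta)$ are trigonometric polynomials in
$z\in\mathbb T^{\E}:=(\R/2\pi\Z)^{\E}$ and $\theta$, and they do not depend on
$\ell$. If the eigenvalue is simple and $\|\phi\|_{L^2(\Gamma_0)}=1$, the slope of
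its branch is
\begin{equation}\label{velocity}
\langle H'(\theta)\phi,\phi\rangle
=2\int_{\Gamma_0}y'\,{\rm Im}(\bar\Phi\Phi')\,dx
=2k\sum_{e\in\E}[y]_e\,{\rm Im}(\bar\alpha_e\beta_e),
\end{equation}
where $[y]_e$ is the increment of $y$ along $e$.

From here until the end of Section \ref{sec-growth}, Assumption \ref{ass} is in
force. The scaling of \eqref{nls} changes $\|\cdot\|_s$ by bounded factors, so we
may take $k_0=1$. We may also take $f$ real. Then $f=c_e\sin x$ on each edge $e$ of
$\Gamma$, with finitely many nonzero $c_e\in\R$. If $c_e\ne0$, then
\begin{equation}\label{support}
\ell_e\in\pi\Z\ \text{ if $e$ is not pendant},\qquad
\ell_e\in\tfrac\pi2+\pi\Z\ \text{ if $e$ is pendant}.
\end{equation}
We call $k>0$ {\em admissible} if there is $q\in\R$ such that
\begin{itemize}
\item[(i)] $k^2$ is a simple eigenvalue of $H(q)$ and its branch has negative slope
at $q$;
\item[(ii)] $2k^2$ is not an eigenvalue of $H(2q)$;
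\item[(iii)] the Bloch function $\Phi$ of (i) satisfies
$\sum_ec_e^2\int_e\Phi\,dx\ne0$.
\end{itemize}

\begin{lemma}\label{lem-admissible}
There are $\kappa>0$ and a neighborhood $\mathcal U$ of
$(\kappa\ell,\sqrt2\kappa\ell)$ in $\mathbb T^{\E}\times\mathbb T^{\E}$ such that
every $k>0$ with $(k\ell,\sqrt2k\ell)\in\mathcal U$ is admissible.
\end{lemma}

\begin{proof}
Take a small $q_0<0$ and put $\kappa^2=\lambda_*(q_0)$, so that $\kappa\ell_e<\pi$
for all $e$. By \eqref{bottom}, $\lambda_*'(q_0)<0$ and
$\lambda_*(2q_0)>2\kappa^2$. The Bloch function is nearly constant on the support
of $f$. Hence $\kappa$ is admissible with $q=q_0$.

Let $z\in\R^{\E}$ tend to $\kappa\ell$. By the min-max principle, the lowest
eigenvalue of the graph with lengths $z/\kappa$ tends to $\lambda_*(\theta)$. Since
$\lambda_*'(q_0)\ne0$, it takes the value $\kappa^2$ at some $q(z)\to q_0$. Thus
$S(z,q(z))$ has a nontrivial kernel. This kernel is one-dimensional and converges
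to the kernel of $S(\kappa\ell,q_0)$.

Now let $k\ell\equiv z$ and $q=q(z)$. Condition (i) persists by \eqref{velocity}.
Condition (ii) reads $\det S(\sqrt2k\ell,2q)\ne0$ and persists by continuity.
Condition (iii) persists because
$k\int_e\Phi\,dx=\tan(z_e/2)\,(\Phi(0)+\Phi(\ell_e))$ is a continuous function of
$z$, $q$, and the vector in the kernel.
\end{proof}

By Assumption \ref{ass}(b), $\dim\ker S(z,\theta_0)\le1$ for $z$ in a neighborhood
$\mathcal V$ of $\ell$ in $\mathbb T^{\E}$. Let
\[
\mathcal N:=\{n\in\mathbb N:\ n\equiv1\ ({\rm mod}\ 4),\ n\ell\in\mathcal V\}.
\]
For $n\in\mathcal N$, define $f_n:=c_e\sin nx$ on each edge $e$ and
$F_n(\theta):=\sum_{j\in\Z}e^{ij\theta}f_n\circ\T^{-j}$.

\begin{lemma}\label{lem-flat}
Let $n\in\mathcal N$. Then $n^2$ is a flat band. For $\theta$ outside a countable
set, it is a simple eigenvalue of $H(\theta)$ with Bloch function
$F_n(\theta)\ne0$. If also $m\in\mathcal N$, $m>n$, and $k=\sqrt{m^2-n^2}$ is
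admissible, with $q$ and $\Phi$ as above, then
\[
g(\theta):=\int_{\Gamma_0}F_n(\theta)\,\Phi\,\overline{F_m(\theta+q)}\,dx
\]
is a nonzero trigonometric polynomial.
\end{lemma}

\begin{proof}
By \eqref{support}, $f_n=f$ and $f_n'=nf'$ at the ends of every edge, so $f_n$ is an
eigenfunction with eigenvalue $n^2$. The Bloch function $F_n(\theta)$ vanishes
identically for at most finitely many $\theta$ modulo $2\pi$. Hence some branch
equals $n^2$ identically. There is only one such branch because
$n\ell\in\mathcal V$, and the other branches take the value $n^2$ on a countable
set.

Let $c_e\ne0$ and $r=m\pm n$. By \eqref{support}, $\sin r\ell_e=0$. Moreover,
either $\cos r\ell_e=1$, or $e$ is pendant and $\Phi'(\ell_e)=0$. Two integrations
by parts give
\[
(r^2-k^2)\int_e\Phi\cos rx\,dx=\Phi'(\ell_e)-\Phi'(0)=-k^2\int_e\Phi\,dx.
\]
Since $r^2-k^2=2n(n\pm m)$, we obtain
$\int_e\Phi\sin nx\sin mx\,dx=\frac m{2n}\int_e\Phi\,dx$. Consequently,
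\[
\frac1{2\pi}\int_0^{2\pi}g(\theta)\,d\theta=\int_\Gamma\Phi f_nf_m\,dx
=\frac m{2n}\sum_ec_e^2\int_e\Phi\,dx\ne0. \qedhere
\]
\end{proof}

\section{Resonant Bloch waves}\label{sec-waves}

In this section we choose $3K+2$ Bloch waves whose only nontrivial cubic
resonances form a chain of $K$ quartets.

\begin{lemma}\label{lem-integers}
For all $\eta\in(0,1)$ and $K\in\mathbb N$ there are $n_0,\dots,n_K\in\mathcal N$
such that
\begin{enumerate}
\item $(1+\eta)n_{j-1}\le n_j\le(1+2\eta)n_{j-1}$ for $1\le j\le K$;
\item $k_j:=(n_j^2-n_{j-1}^2)^{1/2}$ is admissible for $1\le j\le K$;
\item $n_i^2+n_l^2-n_r^2$ is not a flat band whenever $r\notin\{i,l\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be an interval with $|I|\le MN$, and let $\psi\in C^2(I)$ be real with
$M^{-1}\le N|\psi''|\le M$. Van der Corput's estimate \cite[Theorem 2.2]{GK} gives
$\sum_{m\in I\cap\Z}e^{i(\alpha m+\beta\psi(m))}=\mathcal O(N^{1/2})$ for fixed real
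$\alpha$ and $\beta\ne0$. Let $\chi$ be an almost periodic sequence and $F$ an
almost periodic function, and let $\mathcal M$ denote the mean value. Uniform
approximation by trigonometric polynomials shows that
\begin{equation}\label{equidistribution}
\sum_{m\in I\cap\Z}\chi(m)F(\psi(m))=|I|\,\mathcal M(\chi)\mathcal M(F)+o(N)
\quad\text{as }N\to\infty,
\end{equation}
uniformly in $I$ and $\psi$ for fixed $M$, $\chi$, and $F$. We will use this for
\begin{equation}\label{psi}
\psi(m)=(am^2+b)^{1/2},\qquad \psi''=ab\,\psi^{-3}.
\end{equation}

Using continuous bump functions on $\mathcal V$ and $\mathcal U$, choose almost
periodic $\chi$ and $F$ with values in $[0,1]$ such that $\chi(1)=F(\kappa)=1$,
$\chi$ vanishes on $\mathbb N\setminus\mathcal N$, and $F$ vanishes at
non-admissible $k>0$. Both are nonnegative and not identically zero, so their
means are positive. In particular, $\mathcal N$ is infinite.

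Take $n_0=N\in\mathcal N$ large, depending on $\eta$ and $K$. Suppose that
$n_0,\dots,n_{j-1}$ have been chosen, and put
$I=[(1+\eta)n_{j-1},(1+2\eta)n_{j-1}]$. By \eqref{equidistribution} with $a=1$ and
$b=-n_{j-1}^2$, at least $cN$ integers $m\in I\cap\mathcal N$ satisfy (2) with
$n_j=m$. Here $c>0$ does not depend on $N$. It remains to show that (3) excludes
only $o(N)$ integers.

Each of the finitely many new expressions in (3) has the form $am^2+b$ with
$a\in\{-1,1,2\}$ and $M^{-1}N^2\le|b|\le MN^2$, where $M=M(\eta,K)$. Flat bands are
positive by \eqref{bottom}, and their square roots are zeros of
$d(k):=\det S(k\ell,0)$. The closure of $\{k\ell:k>0\}$ in $\mathbb T^{\E}$ is a
subtorus. On it $\det S(\cdot,0)$ is analytic, and it is not identically zero
because $H(0)$ has discrete spectrum. Hence its zero set has Haar measure zero.
Therefore $F_\gamma:=\max(1-|d|/\gamma,0)$ satisfies $\mathcal M(F_\gamma)\to0$ as
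$\gamma\to0$.

At most $\gamma N+1$ integers $m\in I$ satisfy $0\le am^2+b\le\gamma N^2$. On the
subinterval where $am^2+b\ge\gamma N^2$, formula \eqref{psi} allows us to apply
\eqref{equidistribution} to $1$ and $F_\gamma$. So at most
$\gamma N+|I|\mathcal M(F_\gamma)+o(N)$ integers are excluded. Since $\gamma>0$ is
arbitrary, this number is $o(N)$.
\end{proof}

Fix these integers, and let $q_j$ be the quasi-momentum associated with $k_j$. For
small $\theta$, let $q_j(\theta)$ be the point near $q_j$ where the branch through
$(q_j,k_j^2)$ takes the value $k_j^2+\lambda_*(\theta)$. The function
$q_j(\theta)$ is analytic, even, and not constant.

Consider the free abelian group with generators
$\sA_0,\sB_1,\dots,\sB_K,\sP_1,\dots,\sP_K,\sC$, and define
$\sA_1,\dots,\sA_K$ by
\begin{equation}\label{quartet}
\sA_{j-1}+\sP_j=\sA_j+\sB_j,\qquad 1\le j\le K.
\end{equation}
Let $\W$ be the set of all $\sA_j$, $\sB_j$, $\sP_j$, and $\sC$. Given parameters
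$\vartheta=(\vartheta_0,\dots,\vartheta_{K+1})$, we assign a quasi-momentum
$\theta_\xi\in\R$ and a frequency $\lambda_\xi$ to every element $\xi$ of the group.
The assignment is additive and is given on the generators by
\[
\begin{array}{c|cccc}
\xi&\sA_0&\sB_j&\sP_j&\sC\\ \hline
\theta_\xi&\vartheta_0&\vartheta_j&q_j(\vartheta_j)&\vartheta_{K+1}\\
\lambda_\xi&n_0^2&\lambda_*(\vartheta_j)&k_j^2+\lambda_*(\vartheta_j)&
\lambda_*(\vartheta_{K+1})
\end{array}
\]
It follows that $\lambda_{\sA_j}=n_j^2$ for all $j$.

By Lemma \ref{lem-flat}, there is a point $\vartheta^*=(\vartheta_0^*,0,\dots,0)$
at which the following holds. For each $\xi\in\W$, the number $\lambda_\xi$ is a
simple eigenvalue of $H(\theta_\xi)$. The normalized eigenfunctions $\phi_\xi$ and
the slopes $v_\xi$ satisfy
\begin{equation}\label{coefficients}
v_{\sA_j}=0,\qquad v_{\sP_j}<0,\qquad
g_j:=4\sigma\int_{\Gamma_0}\phi_{\sA_{j-1}}\phi_{\sP_j}
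\bar\phi_{\sA_j}\bar\phi_{\sB_j}\,dx\ne0.
\end{equation}
Here we used that $\phi_{\sB_j}$ is constant at $\vartheta^*$. These properties
persist in an open box $\mathcal B$ around $\vartheta^*$, where we choose
$\phi_\xi$ continuous in $\vartheta$. We take $\mathcal B$ so small that
$\lambda_{\sB_j},\lambda_{\sC}\le1$.

\begin{lemma}\label{lem-closed}
For a dense set of $\vartheta\in\mathcal B$, which we call nonresonant, the
following holds. The numbers $\lambda_\xi$, $\xi\in\W$, are distinct. If
$\xi_1,\xi_2,\xi_3\in\W$ and $\xi=\xi_1+\xi_2-\xi_3\notin\W$, then $\lambda_\xi$ is
not an eigenvalue of $H(\theta_\xi)$.
\end{lemma}

\begin{proof}
The functions $\lambda_\xi$, $\xi\in\W$, are distinct analytic functions on
$\mathcal B$. By analyticity and Baire's theorem, it is enough to exclude an
identity
\begin{equation}\label{identity}
\lambda_\xi=\Lambda(\theta_\xi)\quad\text{on all of }\mathcal B,
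\end{equation}
where $\Lambda$ is a branch and $\xi=\xi_1+\xi_2-\xi_3\notin\W$.

Suppose first that $\lambda_\xi$ is constant. Then either all of
$\xi_1,\xi_2,\xi_3$ are of type $\sA$, or, up to the order of $\xi_1$ and $\xi_2$,
we have $\xi_1=\sA_i$ and $\xi_2-\xi_3\in\{0,\pm(\sP_j-\sB_j)\}$. By
\eqref{quartet}, in both cases $\xi=\sA_i+\sA_l-\sA_r$. Since $\xi\notin\W$, we
have $r\notin\{i,l\}$. As $\partial\theta_\xi/\partial\vartheta_0=1$, the branch
$\Lambda$ is constant. This contradicts Lemma \ref{lem-integers}(3).

Suppose now that $\lambda_\xi$ depends on some $\vartheta_j$, necessarily with
$j\ge1$. Then $\Lambda$ is not constant and $\theta_\xi$ depends on $\vartheta_j$.
Both $\lambda_\xi$ and $\theta_\xi$ are sums of functions of one variable. For
$i\ne j$, the mixed derivative of \eqref{identity} is therefore
\[
\Lambda''(\theta_\xi)\,\frac{\partial\theta_\xi}{\partial\vartheta_i}\,
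\frac{\partial\theta_\xi}{\partial\vartheta_j}=0.
\]
A nonconstant nonnegative function on $\R$ is not affine, so
$\Lambda''\not\equiv0$. Hence $\theta_\xi$ depends on $\vartheta_j$ only.

The functions $1$, $\theta$, and $q_i(\theta)$ are linearly independent. So $\xi$
contains only the generators associated with $\vartheta_j$. Its coefficients add up
to one. If $j=K+1$, then $\xi=\sC\in\W$, which is excluded. Otherwise
$\xi=(1-m)\sB_j+m\sP_j$. The coefficient of $\sP_j$ in any element of $\W$ is $0$
or $1$, so $m\in\{-1,0,1,2\}$. The values $m=0,1$ give $\xi\in\W$. For $m=-1$ we
have $\lambda_\xi=-k_j^2<0$ at $\vartheta^*$. For $m=2$ we have
$(\theta_\xi,\lambda_\xi)=(2q_j,2k_j^2)$ at $\vartheta^*$, and \eqref{identity}
contradicts condition (ii).
\end{proof}

The relations \eqref{quartet} are the only nontrivial relations
$\xi_1+\xi_2=\xi_3+\xi_4$ in $\W$. Indeed, the coefficient of $\sA_0$ shows that
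both sides contain the same number of elements of type $\sA$. If this number is
zero or two, the relation is trivial by linear independence. If it is one, the
assertion follows from $\sA_j-\sA_i=\sum_{i<l\le j}(\sP_l-\sB_l)$.

We attach an amplitude $u_\xi(X,T)$, $X\in\R$, to each $\xi\in\W$, and also write
$A_j,B_j,P_j,C$ for these amplitudes. The {\em amplitude equations} are
\begin{equation}\label{amplitude}
i(\partial_T+v_\xi\partial_X)u_\xi+\frac{\partial\Ham}{\partial\bar u_\xi}=0,
\qquad\xi\in\W,
\end{equation}
where
\begin{align*}
\Ham&:=\sigma\sum_{\xi_1+\xi_2=\xi_3+\xi_4}
u_{\xi_1}u_{\xi_2}\bar u_{\xi_3}\bar u_{\xi_4}
\int_{\Gamma_0}\phi_{\xi_1}\phi_{\xi_2}\bar\phi_{\xi_3}\bar\phi_{\xi_4}\,dx\\
&=\sum_{\xi,\zeta\in\W}\chi_{\xi\zeta}|u_\xi|^2|u_\zeta|^2
+2\,{\rm Re}\sum_{j=1}^Kg_jA_{j-1}P_j\bar A_j\bar B_j.
\end{align*}
Here $\chi_{\xi\xi}=\sigma\int_{\Gamma_0}|\phi_\xi|^4dx$ and
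$\chi_{\xi\zeta}=2\sigma\int_{\Gamma_0}|\phi_\xi|^2|\phi_\zeta|^2dx$ for
$\xi\ne\zeta$. System \eqref{amplitude} is defined for every
$\vartheta\in\mathcal B$, whether nonresonant or not. We understand it in integral
form along the characteristics.

\begin{lemma}\label{lem-amplitude}
Bounded data with compact support generate a unique solution of \eqref{amplitude}
which is bounded and has compact support on every bounded time interval. Smooth
data give a smooth solution. If the parameters converge in $\mathcal B$, and the
data converge in $L^2(\R)$ and stay uniformly bounded, then the solutions converge
in $L^2(\R)$ at each time.
\end{lemma}

\begin{proof}
Local solutions exist by contraction in $L^\infty$. The Hamiltonian is invariant
under a common phase rotation of all $A_j$, and $v_{\sA_j}=0$. Hence
$\sum_j|A_j|^2$ does not depend on $T$. The modulus $|C|$ is constant along its
characteristics. Along their characteristics, $|P_j|$ and $|B_j|$ change at rates
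at most $M|B_j|$ and $M|P_j|$, respectively. This gives $L^\infty$ bounds on bounded
time intervals, which are uniform for bounded data and locally uniform in
$\vartheta$. Compact support follows from the finite speed of propagation, and
smoothness from differentiating the equations. The last assertion follows from
Gronwall's inequality in $L^2(\R)$ and the strong continuity of translations.
\end{proof}

\section{Growth of Sobolev norms from small data}\label{sec-growth}

\subsection{Idea of the proof}

The waves $\sA_j$ are superpositions of edge-localized modes and do not move. Each
quartet \eqref{quartet} lifts mass from $\sA_{j-1}$ to $\sA_j$ and consumes an equal
mass of the travelling wave $\sP_j$. A mass $\mu$ brought to the top level has
squared $H^s$ norm about $\mu n_K^{2s}$. The waves consumed on the way have squared
$H^s$ norm about $\mu\sum_jk_j^{2s}$. Since $\sum_jk_j^2\le n_K^2$, the second
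quantity is much smaller than the first when $s>1$ and the steps are short.

The difficulty is that $\mu$ and the coefficients $g_j$ are very small. The
transfer is therefore slow, and the nonlinear frequency shifts destroy the
resonance before it takes place. We cancel these shifts with the low-frequency
wave $\sC$, whose intensity is transported unchanged and can be prescribed freely.

Theorem \ref{th-growth} is a consequence of two claims. Below, $\|\cdot\|$ is the
norm of $L^2(\R)$.

\begin{claim}\label{claim-front}
Let $\mu>0$ and $0<\rho\le\frac1{8K}$. There are $\vartheta\in\mathcal B$, $T_*>0$,
and a bounded solution of \eqref{amplitude} on $[0,T_*]$ with compact support such
that, for $1\le j\le K$,
\begin{gather*}
\|A_0(0)\|^2,\ \|B_j(0)\|^2,\ \|C(0)\|^2\le\mu,\qquad
\|A_j(0)\|^2\le2\rho\mu,\qquad \|P_j(0)\|^2\le3\mu,\\
\|A_K(T_*)\|^2\ge\mu/2.
\end{gather*}
\end{claim}

\begin{claim}\label{claim-approx}
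Let $\vartheta$ be nonresonant, and let $(u_\xi)$ be a smooth solution of
\eqref{amplitude} on $[0,T_*]$ with compact support. There are strong solutions
$\Psi_h$ of \eqref{nls}, $h>0$, such that for $1\le s\le2$,
\begin{align*}
\lim_{h\to0}\|\Psi_h(0)\|_s^2&=\sum_{\xi\in\W}(1+\lambda_\xi)^s\|u_\xi(0)\|^2,\\
\liminf_{h\to0}\|\Psi_h(T_*/h)\|_s^2&\ge(1+n_K^2)^s\|A_K(T_*)\|^2.
\end{align*}
\end{claim}

\begin{proof}[Proof of Theorem \ref{th-growth}]
Apply Claim \ref{claim-front} with $\mu=2R^2n_K^{-2s}$. Then
\begin{equation}\label{final}
(1+n_K^2)^s\|A_K(T_*)\|^2>R^2.
\end{equation}
By Lemma \ref{lem-integers}(1), we have $1\le k_j^2\le8\eta n_K^2$ and
$n_K\ge(1+\eta)^Kn_0$. Together with $\sum_jk_j^2\le n_K^2$, this gives
$\sum_jk_j^{2s}\le(8\eta)^{s-1}n_K^{2s}$. Therefore
\begin{equation}\label{initial}
\sum_{\xi\in\W}(1+\lambda_\xi)^s\|u_\xi(0)\|^2
\le MR^2\left(\eta^{s-1}+K(1+\eta)^{-2K}+K\rho\right)
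\end{equation}
with an absolute constant $M$. We choose first $\eta$, then $K$, and then $\rho$, so
that the right-hand side is less than $\delta^2$.

By Lemmas \ref{lem-closed} and \ref{lem-amplitude}, we can mollify the data and move
$\vartheta$ to a nearby nonresonant point in such a way that \eqref{final} still
holds and the left-hand side of \eqref{initial} stays below $\delta^2$. Claim
\ref{claim-approx} then gives \eqref{growth} for small $h$, with $t_0=T_*/h$.
\end{proof}

\subsection{Proof of Claim \ref{claim-front}}\label{sec-claim1}

Take $\vartheta=(\vartheta_0^*,0,\dots,0,\vartheta_{K+1})$ with a small
$\vartheta_{K+1}>0$. By \eqref{bottom} and \eqref{coefficients}, the velocities are
\[
v_{\sA_j}=v_{\sB_j}=0,\qquad v_{\sP_j}=-w_j<0,\qquad
v_{\sC}=\lambda_*'(\vartheta_{K+1})=:\epsilon^2.
\]
The numbers $w_j$ and $g_j$ are fixed, while $\epsilon>0$ is as small as we wish.

\medskip
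\noindent{\em Step 1: reduction to ordinary differential equations.}
Put
\[
\tau:=T-\epsilon^{-2}X,\qquad
\epsilon_j:=\epsilon\,(\epsilon^2+w_j)^{-1/2},\qquad
\Omega_j:=\sigma j\Omega,
\]
where $\Omega>1$ will be a large number independent of $\epsilon$. In the strip
$0\le X\le\mu$ we look for a solution of the form
\begin{equation}\label{front}
\begin{aligned}
A_j&=a_j(\tau),&\qquad
B_j&=b_j(\tau)\,e^{i\Omega_jX(\epsilon^{-2}+w_j^{-1})},\\
|C|^2&=U(\tau),&\qquad
P_j&=\epsilon_j\,p_j(\tau)\,e^{i\Omega_j(T+X/w_j)}.
\end{aligned}
\end{equation}
The equation for $C$ only determines its phase along the lines $\tau={\rm const}$,
and this phase does not enter the other equations. Thus any bounded function
$U\ge0$ may be prescribed.

We have $(\partial_T-w_j\partial_X)\tau=\epsilon_j^{-2}$ and
$(\partial_T-w_j\partial_X)(T+X/w_j)=0$. Hence the remaining equations become
\begin{equation}\label{ode}
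ia_j'+\frac{\partial\tilde\Ham}{\partial\bar a_j}=0,\qquad
ib_j'+\frac{\partial\tilde\Ham}{\partial\bar b_j}=0,\qquad
ip_j'+\frac{\partial\tilde\Ham}{\partial\bar p_j}=0,
\end{equation}
where $\tilde\Ham$ is $\Ham$ evaluated on \eqref{front}. The $j$-th quartet term of
$\tilde\Ham$ is
$2\epsilon_j\,{\rm Re}\,(g_je^{i\Omega_j\tau}a_{j-1}p_j\bar a_j\bar b_j)$. Let
$\varphi_j$ be the argument of the expression in parentheses, and let
$J_j:=|b_j|^2$ for $1\le j\le K$.

System \eqref{ode} preserves the relations
\begin{equation}\label{actions}
|p_j|^2=2-J_j\quad(1\le j\le K),\qquad
|a_j|^2=J_j-J_{j+1}\quad(0\le j\le K),
\end{equation}
where $J_0:=1$ and $J_{K+1}:=0$. We impose them. In the region $1>J_1>\dots>J_K>0$
none of $a_j,b_j,p_j$ vanishes. There, up to a function of $U$ alone,
\[
\tilde\Ham=V(J)+U\sum_{j=1}^Kd_jJ_j+\epsilon\sum_{j=1}^KG_j(J)\cos\varphi_j.
\]
Here $V$ is a quadratic polynomial whose coefficients are bounded as
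$\epsilon\to0$, and
\begin{align*}
G_j(J)&=2|g_j|(\epsilon^2+w_j)^{-1/2}
\big[(J_{j-1}-J_j)(2-J_j)(J_j-J_{j+1})J_j\big]^{1/2},\\
d_j&=2\big(\chi_{\sC\sA_j}-\chi_{\sC\sA_{j-1}}+\chi_{\sC\sB_j}
-\epsilon_j^2\chi_{\sC\sP_j}\big).
\end{align*}
As $\epsilon\to0$, the function $|\phi_{\sC}|^2$ tends uniformly to $1/|\Gamma_0|$,
where $|\Gamma_0|$ is the total length of $\Gamma_0$. Therefore
\begin{equation}\label{dj}
d_j\to4\sigma/|\Gamma_0|\ne0\qquad\text{for every }j.
\end{equation}
In polar coordinates, \eqref{ode} gives $J_j'=\partial\tilde\Ham/\partial\varphi_j$
and $\varphi_j'=\Omega_j-\partial\tilde\Ham/\partial J_j$, that is,
\begin{equation}\label{reduced}
J_j'=-\epsilon G_j(J)\sin\varphi_j,\qquad
\varphi_j'=\Omega_j-d_jU-\partial_jV(J)-\epsilon R_j(J,\varphi),
\end{equation}
where $R_j:=\sum_l\partial_jG_l(J)\cos\varphi_l$. Conversely, every solution of
\eqref{reduced} in this region gives a solution of \eqref{ode}, once the individual
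phases are integrated.

\medskip
\noindent{\em Step 2: choice of the control $U$.}
Put $J_j^0:=(K+1-j)\rho$. Consider the polygonal path which starts at $J^0$ and
increases $J_1,J_2,\dots,J_K$ by $\frac34$, one after another and in this order. Let
$\mathcal K$ be its closed $\frac\rho4$-neighborhood in the maximum norm. It is a
compact subset of the region $1>J_1>\dots>J_K>0$. On $\mathcal K$, the functions
$G_j$ are bounded below, and $V$ and $G_j$ are bounded in $C^2$, uniformly for small
$\epsilon$. From now on, constants may depend on $\rho$ and on the chosen waves, but
not on $\epsilon$ or $\Omega$.

We start from $J(0)=J^0$ and $\varphi(0)=0$, and take $U=0$ for $\tau<0$. For
$j=1,\dots,K$ in turn, we perform two operations.
\begin{itemize}
\item {\em Waiting.} Keep $U=0$ until $\varphi_j\equiv-\frac\pi2$ modulo $2\pi$.
\item {\em Transfer.} Set
\begin{equation}\label{feedback}
U=d_j^{-1}\big(\Omega_j-\partial_jV(J)-\epsilon R_j(J,\varphi)\big)
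\end{equation}
until $J_j=J_j^0+\frac34$. During this time $\varphi_j'=0$ and
$J_j'=\epsilon G_j(J)$.
\end{itemize}
The last transfer ends at a time $\tau_1$, and we take $U=0$ for $\tau>\tau_1$.
Evaluating \eqref{feedback} along the trajectory defines the function $U(\tau)$.

Let $\Omega$ be large. As long as $J\in\mathcal K$, each waiting period lasts
$\mathcal O(1/\Omega)$ and each transfer lasts $\mathcal O(1/\epsilon)$. By
\eqref{dj}, $d_j$ and $\Omega_j$ have the same sign. Hence
\begin{equation}\label{control}
\tau_1\le M/\epsilon,\qquad 0\le U\le M\Omega.
\end{equation}

\medskip
\noindent{\em Step 3: $J$ stays in $\mathcal K$ for
$-\mu\epsilon^{-2}\le\tau\le\tau_1+\mu\epsilon^{-2}$.}
This interval consists of $2K+2$ periods, on each of which either $U=0$ or
\eqref{feedback} holds. Fix $l$, and consider any period other than the $l$-th
transfer. While $J\in\mathcal K$, we have
$\varphi_l'=\omega_l(J)+\mathcal O(\epsilon)$, where
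\[
\omega_l=\Omega_l-\partial_lV\qquad\text{or}\qquad
\omega_l=\Omega_l-\partial_lV-\frac{d_l}{d_j}(\Omega_j-\partial_jV)\quad(j\ne l).
\]
By \eqref{dj}, in both cases $|\omega_l|\ge\Omega/2$ and $|\nabla\omega_l|\le M$ for
large $\Omega$ and small $\epsilon$. It follows from \eqref{reduced} that
\begin{align*}
\frac d{d\tau}\Big(J_l-\epsilon\frac{G_l}{\omega_l}\cos\varphi_l\Big)
&=\epsilon\frac{G_l}{\omega_l}(\varphi_l'-\omega_l)\sin\varphi_l
-\epsilon\cos\varphi_l\,\nabla\Big(\frac{G_l}{\omega_l}\Big)\cdot J'\\
&=\mathcal O(\epsilon^2/\Omega).
\end{align*}
The total length of all periods is at most $2\mu\epsilon^{-2}+M\epsilon^{-1}$. So the
displacement of $J_l$ accumulated outside the $l$-th transfer never exceeds
$M(\mu+\epsilon)/\Omega$. We fix $\Omega$ so large that this is less than $\rho/4$.
By continuity in $\tau$, starting from $\tau=0$ in both directions, $J$ never leaves
$\mathcal K$. Moreover,
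\begin{equation}\label{ends}
\begin{aligned}
&\max_l|J_l-J_l^0|\le\rho/4&&\text{for }-\mu\epsilon^{-2}\le\tau\le0,\\
&J_K\ge1/2&&\text{for }\tau_1\le\tau\le\tau_1+\mu\epsilon^{-2}.
\end{aligned}
\end{equation}

\medskip
\noindent{\em Step 4: extension outside the strip.}
Put $T_*:=\tau_1+\mu\epsilon^{-2}$. Formula \eqref{front} defines a solution in the
rectangle $[0,\mu]\times[0,T_*]$. For $X\notin[0,\mu]$ we set $A_j=B_j=0$, which
solves the equations for these amplitudes. There, the equations for $P_j$ and $C$
say that the moduli are constant along the characteristics, and that the phases
change at rates given by the moduli.

Accordingly, we put $|C|^2=U(\tau)$ everywhere. On each characteristic of $P_j$ which
meets the rectangle, we continue $|P_j|$ by its values at the points of entry and
exit. On the other characteristics we put $P_j=0$. All moduli are now known, and the
phases are obtained by integration. The result is a bounded solution on
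$\R\times[0,T_*]$ with compact support.

At $T=0$ and $T=T_*$, the segment $0\le X\le\mu$ corresponds to the two intervals in
\eqref{ends}. Together with \eqref{actions}, this gives the required bounds on $A_j$
and $B_j$. By \eqref{control},
\[
\|C(0)\|^2=\epsilon^2\int_0^{\tau_1}U\,d\tau\le M\Omega\epsilon.
\]
Finally, $|P_j|^2\le2\epsilon_j^2\le2\epsilon^2/w_j$, and $P_j(0)$ is supported in
$[0,\mu+w_jT_*]$. Hence
\[
\|P_j(0)\|^2\le2\epsilon^2\mu/w_j+2\epsilon^2T_*=2\mu+\mathcal O(\epsilon).
\]
Claim \ref{claim-front} follows for small $\epsilon$.

\subsection{Proof of Claim \ref{claim-approx}}\label{sec-claim2}

All functions of $(X,T)$ are now evaluated at $X=hy(x)$ and $T=ht$, and constants
may depend on everything except $h$. For $F(X,T)$ smooth and
$w\in H^2_{\rm NK}(\Gamma_0)$, the function $Fwe^{i(\theta y-\lambda t)}$ satisfies
the NK conditions, because $y$ is constant near the vertices. Direct computation
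gives
\begin{multline}\label{expansion}
(i\partial_t+\Delta)\big(Fwe^{i(\theta y-\lambda t)}\big)\\
=\big[F(\lambda-H(\theta))w+ih(F_Tw+F_XH'(\theta)w)+h^2F_{XX}(y')^2w\big]
e^{i(\theta y-\lambda t)}.
\end{multline}
Let $\W_3:=\{\xi_1+\xi_2-\xi_3:\xi_i\in\W\}$, a set which contains $\W$. Put
\[
\psi_\xi:=h^{1/2}u_\xi\phi_\xi e^{i(\theta_\xi y-\lambda_\xi t)},\qquad
\tilde\Psi:=\sum_{\xi\in\W}\psi_\xi
+h^{3/2}\sum_{\xi\in\W_3}W_\xi(X,T,x)e^{i(\theta_\xi y-\lambda_\xi t)}.
\]
We substitute $\tilde\Psi$ into \eqref{nls} and use \eqref{expansion}. The terms of
order $h^{1/2}$ vanish. The terms of order $h^{3/2}$ vanish if
\begin{multline}\label{corrector}
(H(\theta_\xi)-\lambda_\xi)W_\xi
=i\big(\partial_Tu_\xi\,\phi_\xi+\partial_Xu_\xi\,H'(\theta_\xi)\phi_\xi\big)\\
+2\sigma\sum_{\xi_1+\xi_2-\xi_3=\xi}
u_{\xi_1}u_{\xi_2}\bar u_{\xi_3}\phi_{\xi_1}\phi_{\xi_2}\bar\phi_{\xi_3},
\end{multline}
where the first term on the right is omitted for $\xi\notin\W$.

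For $\xi\notin\W$, the operator on the left is invertible by Lemma \ref{lem-closed}.
For $\xi\in\W$, its kernel is spanned by $\phi_\xi$, and the right-hand side is
orthogonal to $\phi_\xi$ by \eqref{velocity} and \eqref{amplitude}. We apply the
inverse, or the reduced inverse, to each term of \eqref{corrector}. This gives
$W_\xi$ as a finite sum of products $F(X,T)w(x)$. Here $F$ is smooth with compact
support, and $w\in H^2_{\rm NK}(\Gamma_0)$ is smooth on each closed edge.

The remaining error $r$ in \eqref{nls} is continuous on $\Gamma$ and is supported in
$\mathcal O(1/h)$ cells. Both $r$ and its derivative on the edges are
$\mathcal O(h^{5/2})$. Hence, for $0\le t\le T_*/h$,
\[
\|r(t)\|_1\le Mh^2,\qquad
\|\tilde\Psi(t)\|_{L^\infty}+\|\partial_x\tilde\Psi(t)\|_{L^\infty}\le Mh^{1/2}.
\]
Let $\Psi_h$ be the strong solution with $\Psi_h(0)=\sum_{\xi\in\W}\psi_\xi(0)$, and
put $Z(t):=\|\Psi_h(t)-\tilde\Psi(t)\|_1$. Since $Z(0)\le Mh$, Duhamel's formula
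gives
\[
Z(t)\le Mh+M\int_0^t\big(hZ(t')+Z(t')^3\big)\,dt',\qquad 0\le t\le T_*/h.
\]
As long as $Z^2\le h$, Gronwall's inequality yields $Z\le Mhe^{2MT_*}$. By
continuity, this bound holds on the whole interval when $h$ is small. Thus
\begin{equation}\label{approximation}
\Big\|\Psi_h(t)-\sum_{\xi\in\W}\psi_\xi(t)\Big\|_1\le Mh,\qquad0\le t\le T_*/h.
\end{equation}

It remains to compute the norms at $t=T/h$. Summation over the cells gives Riemann
sums, so $\|\psi_\xi\|_0\to\|u_\xi(T)\|$. The computation \eqref{expansion} also
shows that $\|(\Delta+\lambda_\xi)\psi_\xi\|_0=\mathcal O(h)$. Since the
$\lambda_\xi$ are distinct, $\langle\psi_\xi,\psi_\zeta\rangle=\mathcal O(h)$ for
$\xi\ne\zeta$. The functions $(1+\lambda)^{\pm s/2}$ are Lipschitz on $[0,\infty)$,
so the spectral theorem gives
\[
\big\|(1-\Delta)^{\pm s/2}\psi_\xi-(1+\lambda_\xi)^{\pm s/2}\psi_\xi\big\|_0
=\mathcal O(h).
\]
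The upper sign yields the first assertion of Claim \ref{claim-approx}. At
$t=T_*/h$, the bound \eqref{approximation} implies
$\langle\Psi_h,\psi_{\sA_K}\rangle\to\|A_K(T_*)\|^2$. Since
\[
|\langle\Psi_h,\psi_{\sA_K}\rangle|
\le\|\Psi_h\|_s\,\|(1-\Delta)^{-s/2}\psi_{\sA_K}\|_0,
\]
the lower sign yields the second assertion.

\section{Unbounded solutions}\label{sec-unbounded}

We use repeatedly that $\|\cdot\|_s$ is lower semicontinuous with respect to weak
convergence in $L^2(\Gamma)$.

\subsection{Proof of Theorem \ref{th-unbounded}}\label{sec-baire}

The argument uses only the periodicity of $\Gamma$ and the conclusion of Theorem
\ref{th-growth}. Let $\mathcal G_R$ be the set of data in $H^s_{\rm NK}(\Gamma)$ for
which $\|\Psi(t)\|_s>R$ at some time $t>0$. It is open by \eqref{stability} and
lower semicontinuity.

To prove that it is dense, take any solution $\Psi$ in $H^s_{\rm NK}(\Gamma)$ and
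any $\delta>0$. Let $Y$ be a solution satisfying \eqref{growth}, and let $\Psi_j$ be
the solution with data $\Psi(0)+Y(0)\circ\T^{-j}$. The function $\Psi+Y\circ\T^{-j}$
solves \eqref{nls} with an error bounded pointwise by $M|\Psi|\,|Y\circ\T^{-j}|$. By
dominated convergence, this error tends to zero in $L^1([0,t_0];L^2(\Gamma))$ as
$j\to\infty$. By \eqref{stability},
\[
\Psi_j(t_0)\circ\T^j-\Psi(t_0)\circ\T^j\to Y(t_0)\quad\text{in }L^2(\Gamma).
\]
The second term on the left tends weakly to zero. Hence
$\liminf_j\|\Psi_j(t_0)\|_s\ge\|Y(t_0)\|_s>R$. For large $j$, the data $\Psi_j(0)$
therefore belong to $\mathcal G_R$, and they lie within distance $\delta$ of
$\Psi(0)$.

By Baire's theorem, $\mathcal G:=\bigcap_{R\in\mathbb N}\mathcal G_R$ is a dense
$G_\delta$ set. Solutions are bounded on bounded time intervals, so $\mathcal G$ is
exactly the set of data with $\limsup_{t\to+\infty}\|\Psi(t)\|_s=\infty$. Complex
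conjugation reverses time. Intersecting $\mathcal G$ with its complex conjugate
completes the proof.

\subsection{Proof of Theorem \ref{th-generic}}

We show that Assumption \ref{ass} holds for a dense set of lengths and that
\eqref{growth} is an open condition.

\begin{lemma}\label{lem-dense}
If $\Gamma$ has a vertex of degree at least three, then Assumption \ref{ass} holds
for a dense set of $\ell\in(0,\infty)^{\E}$.
\end{lemma}

\begin{proof}
Call a function $c$ on the oriented edges of $\Gamma$ a {\em flow} if its sums over
the incoming and the outgoing edges agree at each non-terminal vertex. Flows with
$c\circ\T=\zeta c$ form the kernel of a matrix whose entries are real Laurent
polynomials in $\zeta$. This matrix has one column for each edge of $\Gamma_0$ and
one row for each non-terminal vertex. It has more columns than rows, because the
degrees add up to $2|\E|$ and one of them exceeds two.

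Let $\E_0\subset\E$ be a minimal set of columns which are linearly dependent over
the field $\R(\zeta)$. The kernel of the corresponding submatrix is spanned by one
vector of Laurent polynomials. Their coefficients form a finitely supported flow
$c\ne0$ on the edges lying over $\E_0$. The submatrix has a one-dimensional kernel
for all but finitely many complex $\zeta$. Fix such a value $\zeta=e^{i\theta_0}$
with $0<\theta_0<2\pi$.

Let $z_0>0$ be small, and suppose that for some $k_0>0$, modulo $2\pi$,
\begin{equation}\label{lengths}
k_0\ell_e\equiv
\begin{cases}
0&\text{if $e\in\E_0$ is not pendant},\\
\pi/2&\text{if $e\in\E_0$ is pendant},\\
z_0&\text{if }e\notin\E_0.
\end{cases}
\end{equation}
Such vectors $\ell$ are dense, since $k_0$ can be arbitrarily large. The function
$f=c_e\sin k_0x$ satisfies Assumption \ref{ass}(a).

To check (b), let $\Phi$ be a Bloch function with quasi-momentum $\theta_0$ and
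eigenvalue $k_0^2$. Put $\Phi_e^-=\Phi(0)$ and $\Phi_e^+=\Phi(\ell_e)$ on the edge
$e$. On non-pendant edges of $\E_0$, both $\Phi$ and $\Phi'$ take equal values at
the two ends. On pendant edges of $\E_0$, the Neumann condition forces $\Phi_e^-=0$.
So the edges of $\E_0$ do not contribute to the identity
$\sum_{e\in\E}[\bar\Phi\Phi']_0^{\ell_e}=0$, which follows from the NK conditions.
Expressing $\Phi'$ on the other edges through $\Phi_e^\pm$, we obtain
\[
\sum_{e\notin\E_0}|\Phi_e^+-\Phi_e^-|^2
=(1-\cos z_0)\sum_{e\notin\E_0}\big(|\Phi_e^+|^2+|\Phi_e^-|^2\big).
\]
Remove the pendant edges over $\E_0$ together with their terminal vertices. The
remaining graph is connected. Let $v$ be a vertex of it where $|\Phi|$ is largest.
Summing along a path from $v$ to $\T v$ gives
\[
|e^{i\theta_0}-1|\,|\Phi(v)|\le Mz_0|\Phi(v)|,
\]
where $M$ depends only on the combinatorial graph.

We take $z_0<\min(\pi,|e^{i\theta_0}-1|/M)$. Then $\Phi$ vanishes at all remaining
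vertices. Hence $\Phi=0$ outside $\E_0$, and on $\E_0$ it equals
$\tilde c_e\sin k_0x$, where $\tilde c$ is a flow with
$\tilde c\circ\T=e^{i\theta_0}\tilde c$. These flows form a one-dimensional space.
\end{proof}

\begin{lemma}\label{lem-open}
For fixed $\sigma$, $\delta$, and $R$, the set of pairs
$(\ell,s)\in(0,\infty)^{\E}\times(1,2]$ for which some strong solution satisfies
\eqref{growth} is relatively open.
\end{lemma}

\begin{proof}
Let $\Psi$ satisfy \eqref{growth} for $(\ell,s)$, and let
$(\tilde\ell,\tilde s)\to(\ell,s)$. Choose a periodic homeomorphism $\iota$ from the
graph with lengths $\tilde\ell$ to the graph with lengths $\ell$. We take it smooth
on the edges and isometric near the vertices, with $\iota'\to1$ and $\iota''\to0$
uniformly. The map $Iu:=u\circ\iota$ preserves the NK conditions, and
\[
\|\Delta Iu-I\Delta u\|_0\le o(1)\|u\|_2.
\]
The norms of $I$ and $I^{-1}$ tend to one in $L^2$ and in $H^2_{\rm NK}$. By
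interpolation, they do so uniformly in all intermediate spaces.

Let $\tilde\Psi$ be the solution on the new graph with data $I\Psi(0)$. Then
eventually $\|\tilde\Psi(0)\|_{\tilde s}<\delta$. The function $I\Psi$ solves
\eqref{nls} on the new graph with an error $o(1)$ in $L^1([0,t_0];L^2)$. So
\eqref{stability} gives $I^{-1}\tilde\Psi(t_0)\to\Psi(t_0)$ in $L^2$. Choose $s'<s$
with $\|\Psi(t_0)\|_{s'}>R$. By lower semicontinuity, eventually
$\|\tilde\Psi(t_0)\|_{\tilde s}\ge\|\tilde\Psi(t_0)\|_{s'}>R$.
\end{proof}

Let $\mathcal L_N$ be the set of $\ell$ for which \eqref{growth} can be achieved with
$\delta=1/N$ and $R=N$, for both values of $\sigma$ and for every $s\in[1+1/N,2]$.
This set is open by Lemma \ref{lem-open} and the compactness of the interval. It is
dense by Lemma \ref{lem-dense} and Theorem \ref{th-growth}. On the dense $G_\delta$
set $\bigcap_N\mathcal L_N$, the conclusion of Theorem \ref{th-growth} holds for
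all $s\in(1,2]$. By Section \ref{sec-baire}, so does the conclusion of Theorem
\ref{th-unbounded}. This proves Theorem \ref{th-generic}.

\section{Examples}\label{sec-examples}

The following graphs satisfy Assumption \ref{ass} with $k_0=1$. Theorems
\ref{th-growth} and \ref{th-unbounded} apply to them, and to their rescalings,
without any perturbation of the lengths.

\begin{example}
The {\em necklace graph} of \cite{GPS,PS} is a chain of rings, each made of two
edges of length $\pi$, joined by links of length $L$. Let $f=\pm\sin x$ on the two
edges of one ring. For every $\theta$, the Bloch functions with eigenvalue $1$ which
are odd under the exchange of the two edges form a one-dimensional space. The even
ones are governed by a unimodular $2\times2$ monodromy matrix with trace $-2\cos L$
\cite{PS}, so there are none if $\cos\theta\ne-\cos L$. Hence Assumption \ref{ass}
holds for every $L>0$. It also holds for the chain of touching rings, $L=0$. On
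that graph the even solutions obey the integrable equation on the line and are
bounded, whereas a generic solution is unbounded.
\end{example}

\begin{example}
Attach a {\em looping edge} $[-\pi,\pi]$ to the line at each point of $L\Z$, and let
$f=\sin x$ on one loop. The even function $\cos x$ on a loop does not contribute to
the derivative condition at the vertex. Hence the restriction to the line of a
Bloch function with eigenvalue $1$ is a combination of $e^{\pm ix}$. It vanishes
unless $\theta\equiv\pm L$, and then only the odd function on the loop is left.
Assumption \ref{ass} holds for every $L>0$.
\end{example}

\begin{example}
Suppose that $\Gamma_0$ has no terminal vertices, has one more edge than vertices,
and has commensurate lengths. The {\em ladder graph} with a rational ratio of rungs
to rails is of this type. Rescale so that all lengths belong to $2\pi\Z$. A Bloch
function with eigenvalue $1$ then takes the same value at all vertices, and this
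value is zero if $e^{i\theta}\ne1$. Such functions correspond to the flows in the
proof of Lemma \ref{lem-dense}. For $e^{i\theta}\ne1$ the matrix of that proof has
independent rows, so its kernel is one-dimensional. A kernel vector with Laurent
polynomial entries gives $f$.
\end{example}

\begin{example}
Cycles are not necessary. The {\em comb graph} has a pendant edge of length $\pi/2$
at each point of $\pi\Z\subset\R$. A Bloch function with eigenvalue $1$ vanishes on
$\pi\Z$ because of the pendant edges. It is therefore determined by the coefficient
of $\sin x$ on $[0,\pi]$. The function $f$ is supported on this segment and on the
two adjacent pendant edges.
\end{example}

Several questions remain open. Our proof gives no rate of growth, and it gives a
limit superior in \eqref{unbounded} rather than a limit. We do not know whether
Theorem \ref{th-generic} holds for all lengths, or for almost all lengths in the
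sense of measure. Finally, the construction uses arbitrarily many cells, so it does
not decide whether unbounded solutions exist on the graphs with finitely many edges
studied in \cite{AST,BMP,KP}.

\end{document}
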